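\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\cB}{\mathcal{B}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\title{Noisy $k$-XOR in the Square Root of the Kikuchi Time\\ and Polynomial Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In noisy $k$-XOR, one must recover a Boolean vector of length $n$ from $m$ random $k$-ary parities, each observed with bias $\delta$. Level $\ell$ of the Kikuchi hierarchy solves the problem from $O(n^{k/2}/(\ell^{k/2-1}\delta^2))$ samples, using a matrix of dimension $\binom n\ell$.

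For every $k\ge3$, we give a recovery and detection algorithm that succeeds when
\[
m\ge(1+\varepsilon)\,\frac{n^{k/2}}{\gamma_k\,\ell^{\,k/2-1}\delta^2},
\]
where $\gamma_k$ is explicit; for example, $\gamma_3\approx11.02$ and $\gamma_4=48$. For fixed $\delta$ and $1\ll\ell\ll n$, it runs in time $\binom n\ell^{1/2+o(1)}$ and polynomial space. A classical quadratic speedup was previously known only for detection at large $k$. The sample bound holds for every bias and all levels $\ell\le cn$.

For even $k$, we also show that the constant $\gamma_k$ is the best possible for statistics built from long trails in the level-$\ell$ Kikuchi graph.

The proof combines a spread family of narrow hypergraphs, which can be listed by backtracking, with an amplification step that needs no additional samples.
\end{abstract}

\section{Introduction}

Noisy $k$-XOR, or sparse LPN, is a standard source of hardness in cryptography \cite{Ale03} and a standard test case for gaps between statistics and computation. Polynomial-time recovery is possible from roughly $n^{k/2}$ samples \cite{FPV15}. With fewer samples, the known algorithms for constant noise pay for the missing data with running time \cite{RRS17,WEM19,BHLM25}.

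Write $\delta$ for the bias of the labels. Mao \cite{Mao26} obtained recovery in time $n^{D+O(1)}$ from $O_k(n^{k/2}/(D^{k/2-1}\delta^2))$ samples, for $D\le0.1\log n/\log\log n$. Schmidhuber and Hastings \cite{SH26} then reached the same curve with a normalized Kikuchi matrix, at all levels $\ell$ with $\ell\log n\le n^{1-\Omega(1)}$. Their algorithm takes time $n^{\ell+O(1)}$ and works with vectors of dimension $\binom n\ell$. Both papers prove low-degree lower bounds that match up to a constant factor in $m$.

For $\ell\gg1$, that constant factor changes the running time by a power. The exponent is also what quantum algorithms improve: they run the Kikuchi method in time about $\binom n\ell^{1/4}$ and with few qubits \cite{SOKB25,SH26}. Gupta, He, O'Donnell and Singer \cite{GHOS26} gave a classical quadratic speedup for detection when $k$ is a large constant. They point out that the quantum speedup remains quartic for small $k$, such as $k=4$, and that the quantum space advantage survives their algorithm.

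\begin{question}
Can noisy $k$-XOR be solved classically, for every $k\ge3$, in time close to $\binom n\ell^{1/2}$ and polynomial space, from no more samples than the level-$\ell$ Kikuchi graph needs?
\end{question}

We give such an algorithm. Halving an exponent means little if the sample constant is left unspecified, so we compute the constant. For even $k$ we match it with a lower bound for trails in the Kikuchi graph.

\subsection{Our results}

\begin{definition}[Noisy $k$-XOR]
Let $x\in\{\pm1\}^n$ and $\delta\in(0,1]$. Under $\PP_x$ we observe $m$ independent samples $(\alpha,z)$. Here $\alpha$ is a uniform $k$-subset of $[n]$, and $z=x^\alpha\xi$, where $x^\alpha=\prod_{i\in\alpha}x_i$ and $\xi$ is an independent sign of mean $\delta$. Under $\QQ$ the labels are independent uniform signs. For even $k$, recovery of $x$ is understood up to a global sign.
\end{definition}

Put $h=\lfloor k/2\rfloor$ and
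\begin{equation}\label{eq:gamma}
\gamma_k=
\begin{cases}
k\dbinom{k-1}{h-1}\dfrac{h^h}{(h-1)^{h-1}}, & k\text{ even},\\[12pt]
k\left[\dbinom{k-1}{h}\dbinom{k-1}{h-1}\dfrac{k^k}{(k-1)^{k-1}}\right]^{1/2}, & k\text{ odd},
\end{cases}
\qquad
m_0=\frac{n^{k/2}}{\gamma_k\,\ell^{\,k/2-1}\delta^2}.
\end{equation}

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]\label{thm:informal}
Fix $k\ge3$ and $\varepsilon>0$. Let $1\le\ell\le cn$, let $\delta\in(0,1]$, and suppose $m\ge(1+\varepsilon)m_0$. With probability $1-o(1)$, one can distinguish $\PP_x$ from $\QQ$ and recover all but $\varepsilon n$ coordinates of $x$, in either
\begin{itemize}
\item[(a)] time $(n/\ell)^{\ell/2}(2/\delta)^{O(\ell+\log n)}$ and space $\mathrm{poly}(n/\delta)$, or
\item[(b)] time $(n/\ell)^{\ell}\,2^{O(\ell)}\,\mathrm{poly}(n/\delta)$.
\end{itemize}
Recovery is exact if $\ell\le cn/(\log n)^{2/(k-2)}$.
\end{theorem}

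For fixed $\delta$, taking $\ell=2D$ in (a) gives time $n^{D+O(1)}$ and polynomial space from
\[
m\ge\frac{1+\varepsilon}{2^{k/2-1}\gamma_k}\cdot\frac{n^{k/2}}{D^{\,k/2-1}\delta^2}
\]
samples, for all $D$ up to a constant times $n$. The leading constant is about $0.064$ for $k=3$, against about $6.93$ in \cite{Mao26}.\footnote{We quote the constant $2^kk^{k/2}/k!$ from the introduction of \cite{Mao26}. For $k$ in the hundreds, the constants printed there are smaller than ours. This appears to come from a slip: the count of rings and chains has $(k!)^r$ where the count of one gadget has $(k!)^{2r}$. Restoring the exponent multiplies those constants by $\sqrt{k!}$, which makes them larger than ours.} The table treats $k=4$, fixed $\delta$ and $m=\kappa n^2/\delta^2$. It shows the leading term of the time exponent as $\kappa\to0$, omitting factors $1+\varepsilon$.

\begin{center}
\begin{tabular}{lccl}
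\hline
& Time exponent & Space & Range\\
\hline
Mao \cite{Mao26} & $10.67/\kappa$ & polynomial & $1/\kappa\lesssim\log n/\log\log n$\\
Schmidhuber--Hastings \cite{SH26} & $O(1/\kappa)$ & $n^{\Theta(1/\kappa)}$ & $1/\kappa\le n^{1-\Omega(1)}$\\
Babakhani et al.\ \cite{BFKCS26}, detection & $0.17/\kappa$ & $n^{\Theta(1/\kappa)}$ & $\kappa$ fixed\\
Theorem~\ref{thm:informal}(a) & $1/(96\kappa)$ & polynomial & $1/\kappa\le cn$\\
\hline
\end{tabular}
\end{center}

Our range for exact recovery is optimal up to the value of $c$, since that task requires $\Omega(n\delta^{-2}\log n)$ samples \cite{SH26}. Part (b) also removes the restriction $\delta^{-2}=O(\sqrt{n/\ell})$ that \cite{SH26} needs for odd $k$.

Our second result shows that $\ell$ in Theorem~\ref{thm:informal} is the Kikuchi level itself, and not a rescaling of it. A \emph{trail} in the Kikuchi graph is a walk that uses no sample twice.

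\begin{theorem}[Informal version of Theorem~\ref{thm:barrier}]
Let $k\ge4$ be even and $m\le(1-\varepsilon)m_0$. Then every linear combination of label products along trails of length at least $C\ell\log(en/\ell)$ in the level-$\ell$ Kikuchi graph has vanishing distinguishing advantage.
\end{theorem}

At equal levels, the quantum Kikuchi algorithms are therefore at most quadratically faster than a classical algorithm, for every $k\ge3$ and fixed bias, and they have no superpolynomial advantage in space.

\paragraph{Scope of the results.}
The lower bound concerns trail statistics. It does not cover every algorithm that uses a Kikuchi matrix. Our hidden constants depend on $k$ and $\varepsilon$ and are large, so the improvement is asymptotic. We do not address refutation, which \cite{SH26} handles, or semirandom instances, which \cite{GHOS26} handles.

\subsection{Related work}

\paragraph{Hypergraph statistics.}
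Li \cite{Li25} introduced chains of small gadgets for tensor PCA, and Mao \cite{Mao26} brought them to noisy $k$-XOR. Both use color coding \cite{AYZ95}, as Hopkins and Steurer did for self-avoiding walks \cite{HS17}. We keep their outline: sum label products over hypergraphs in which variables cancel in pairs, bound the moments, and finish with a majority vote. Our hypergraph family, its analysis, the rounding and the backtracking implementation are different. Babakhani et al.\ \cite{BFKCS26} enumerate all even covers of a fixed size by meeting in the middle. They obtain an explicit detection constant, and recovery with a logarithmic loss.

\paragraph{Speeding up the Kikuchi method.}
The square root in our time bound is the birthday-paradox saving exploited in \cite{GHOS26}. Starting a walk from a product of observed clauses is also the idea behind the guiding state of \cite{SOKB25}. Counting walks up to the order of commuting steps goes back to Cartier and Foata \cite{CF69}.

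\paragraph{Amplification and low noise.}
Our amplification step applies the reverse hypercontractive inequality of Mossel, Oleszkiewicz and Sen \cite{MOS13}. Other amplification theorems for sparse LPN appear in \cite{AGL26}. When the noise rate is polynomially small, Gaussian elimination gives different tradeoffs \cite{CSZ25,Ban26}.

\section{Technical Overview}

\paragraph{Narrow hypergraphs.}
We list the samples of a hypergraph in an order such that only about $\ell$ variables are open at any time, where a variable is open if it has appeared exactly once. The list opens $\ell$ variables, continues for many steps at that width, and then closes them. At the density $m_0$ with fixed bias, the expected number of partial lists with $w\le\ell$ open variables is at most about $(n/\ell)^{w/2}$. This is the square root of the number of possible sets of open variables. Backtracking therefore finds all complete lists quickly, with no table.

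\paragraph{Counting each hypergraph once.}
Reordering commuting steps gives the same product of labels and no new information. We generate hypergraphs from small trees, in such a way that the order of the steps can be read back from the hypergraph. The number of these trees determines $\gamma_k$. The same decoding, applied to a part of a hypergraph, shows that the family is \emph{spread}: no set of clauses lies in too many members. All moment bounds follow from this.

\paragraph{Rounding and amplification.}
When $\ell$ is large, two random members of the family share many clauses, so Chebyshev's inequality is not available. We leave $r$ variables uncancelled and show that the second moment is at most $e^{\eta r}$ for a small $\eta$. By symmetry, each of the $r$ positions then carries little noise. A fourth moment bound gives recovery with probability $e^{-O(\ell+\log n)}$. This is enough, because we can rerun the algorithm on many randomly corrupted copies of the same input.

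\section{Preliminaries}

\paragraph{Notation and constants.}
Fix $k\ge3$ and $\varepsilon\in(0,1/2]$. Write $\gamma=\gamma_k$, $\Delta=n/\ell$ and $(n)_j=n(n-1)\cdots(n-j+1)$. We use the bound $(n)_j\ge(n/3)^j$ for $j\le n$. Choose $\theta\in(0,1/2)$ and $\eta$ so that
\begin{equation}\label{eq:theta}
(1+\theta)^5(1-\theta)^{-2}+2\theta<1+\varepsilon,\qquad \eta=\frac{\varepsilon}{650k}.
\end{equation}
Four more large constants $B,\ell_0,\Lambda,\Delta_0$ are fixed below, in this order. We assume $\ell\ge\ell_0$ and $\Delta\ge\Delta_0$. The letters $c,C$ denote positive constants that depend only on $k$ and $\varepsilon$, and not on $\Delta_0$ except in the statement of Theorem~\ref{thm:main}.

\subsection{The Poisson model}

We order each sampled set at random, so that $\alpha$ is uniform among the $(n)_k$ tuples of distinct variables. In the \emph{Poisson model} with rate $p$ and bias $\beta$, the number of samples is Poisson with mean $p(n)_k$. Let $Y_\alpha$ be the sum of the labels observed at $\alpha$, and put
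\[
Z_\alpha=\frac{x^\alpha Y_\alpha}{p\beta},\qquad \lambda=\frac1{p\beta^2}.
\]
The $Z_\alpha$ are independent. Their first four cumulants are $1$, $\lambda$, $p^{-2}\beta^{-2}\le\lambda^2$ and $p^{-3}\beta^{-4}\le\lambda^3$. Hence
\begin{equation}\label{eq:Z}
\E Z_\alpha=1,\qquad \E Z_\alpha^2=1+\lambda,\qquad 0\le\E Z_\alpha^j\le(1+2\lambda)^{j-1}\quad(j\le4).
\end{equation}

\subsection{Amplification without new samples}

\begin{lemma}[{\cite[Corollary 1.11]{MOS13}}]\label{lem:MOS}
Let $P$ be a probability measure on a finite set, and let $\mathsf Tg=(1-a)g+a\E_Pg$. Suppose $\mathsf q<\mathsf p<1$ and $(1-\mathsf q)/(1-\mathsf p)\le1/(1-a)$. Then every positive function $g$ on the $m$-fold product satisfies $\|\mathsf T^{\otimes m}g\|_{\mathsf q}\ge\|g\|_{\mathsf p}$, with norms taken under $P^{\otimes m}$.
\end{lemma}

Let $P_\delta$ be the law of one planted sample with bias $\delta$, and let $Q$ be the law of one null sample. To \emph{corrupt} a list of samples, replace each one independently, with probability $\theta$, by a fresh draw from $Q$. This does not require knowledge of $x$. It turns $P_\delta$ into $P_\beta$, where $\beta=(1-\theta)\delta$.

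\begin{lemma}\label{lem:amp}
Let $\psi$ be a $[0,1]$-valued function of $m$ samples whose mean under $P_\beta^{\otimes m}$ is at least $e^{-s}$. Draw $X\sim P_\delta^{\otimes m}$, and let $X'$ be a corrupted copy of $X$. With probability at least $1-e^{-s}$ over $X$,
\[
\E[\psi(X')\mid X]\ge e^{-8s/\theta}.
\]
\end{lemma}

\begin{proof}
Let $\mathsf K$ be the corruption kernel for one sample, and put $a=\theta/2$. Since $P_\beta\le2Q$, every row of $\mathsf K$ dominates $aP_\beta$. So $\mathsf K=aP_\beta+(1-a)\mathsf K'$ for a Markov kernel $\mathsf K'$, which also sends $P_\delta$ to $P_\beta$. As operators on functions, $\mathsf K=\mathsf T\mathsf K'$, where $\mathsf T$ is defined by $P_\delta$ and $a$.

The function $g=(\mathsf K')^{\otimes m}\psi$ takes values in $[0,1]$ and has mean at least $e^{-s}$. Take $\mathsf p=-\mathsf q=a/2$, which is allowed because $(1+a/2)(1-a)\le1-a/2$. Applying Lemma~\ref{lem:MOS} to $g+\zeta$ and letting $\zeta\downarrow0$ gives
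\[
\E(\mathsf K^{\otimes m}\psi)^{-\mathsf p}\le(\E g^{\mathsf p})^{-1}\le(\E g)^{-1}\le e^s.
\]
By Markov's inequality, $\mathsf K^{\otimes m}\psi\le e^{-2s/\mathsf p}=e^{-8s/\theta}$ has probability at most $e^{-s}$.
\end{proof}

\section{Narrow Hypergraphs and the Recovery Statistic}

We describe hypergraphs through their duals. A \emph{node} stands for a sample and has $k$ numbered \emph{ports}. An \emph{edge} joins two ports and stands for a variable shared by two samples.

\subsection{Hypergraph family}

\begin{definition}[Block]
A \emph{block} is a rooted tree on $B$ nodes, where $B\ge4$ is even, with a role assigned to each port. Every node has one \emph{parent port}. For a non-root node, a tree edge joins this port to a port of its parent. The parent port of the root is the \emph{entry}, and one further port of the block is the \emph{exit}. Each of the other $2q:=(k-2)B$ ports is a \emph{read}, a \emph{write} or a \emph{terminal}.
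\end{definition}

Put $d=\lceil k/2\rceil-1$. A node is \emph{heavy} if it has $d$ reads and \emph{light} if it has $d-1$ reads. A \emph{cluster} is a rooted tree of nodes whose non-root nodes are all heavy. A port of a cluster is \emph{free} if it is not a parent port, is not a read, and does not lead to a child in the cluster. Every cluster below has a free port. The first one met in depth-first order, with ports examined in increasing order, is its \emph{outlet}.

\begin{definition}\label{def:B}
The family $\cB$ consists of the following blocks.
\begin{enumerate}
\item For even $k$, a single cluster of $B$ heavy nodes.
\item For odd $k$, a sequence of $B/2$ clusters with light roots and $B/2$ heavy nodes in total. Each root after the first is attached as a child to the outlet of the preceding cluster.
\end{enumerate}
The outlet of the last cluster is the exit, and the unused free ports are writes.
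\end{definition}

Every block of $\cB$ has $q$ reads, $q$ writes and no terminal.

\begin{lemma}\label{lem:count}
As $B\to\infty$ through even integers, $|\cB|^{1/B}\to\gamma$.
\end{lemma}

\begin{proof}
A node with $j$ reads has $k\binom{k-1}j$ choices of parent port and reads. A heavy node has $h$ other ports, and for odd $k$ a light node has $h+1$. The number of sequences of $j$ possibly empty $h$-ary trees with $M$ nodes in total is the Fuss--Catalan number $\frac{j}{hM+j}\binom{hM+j}{M}$. Use $(j,M)=(1,B)$ for even $k$ and $(j,M)=((h+1)B/2,B/2)$ for odd $k$. Then $|\cB|$ equals, respectively,
\[
\left[k\binom{k-1}{h-1}\right]^B\frac{1}{hB+1}\binom{hB+1}{B}
\quad\text{and}\quad
\left[k^2\binom{k-1}{h}\binom{k-1}{h-1}\right]^{B/2}\frac{h+1}{k}\binom{kB/2}{B/2}.
\]
Stirling's formula finishes the proof.
\end{proof}

Fix $B$, and then $\ell_0>3q$, so that
\begin{equation}\label{eq:B}
|\cB|\ge2kB\left(\frac{\gamma}{1+\theta}\right)^B,\qquad \left(1-\frac{3q}{\ell_0}\right)^{-k}\le1+\theta.
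\end{equation}
We also choose four \emph{fixed} blocks, each a path from its entry to its exit. The \emph{opening} block has $2q$ writes, and the \emph{closing} block has $2q$ reads. The two \emph{marked} blocks have one terminal each. The first has $q$ reads and $q-1$ writes, and the second has $q-1$ reads and $q$ writes. Set
\[
R=\left\lfloor\frac{\ell-1}{2q}\right\rfloor,\qquad
w=2qR+1,\qquad
L=\left\lceil\frac{\ln\Delta}{\ln(1+\theta)}\right\rceil,\qquad
r=2\left\lceil\Lambda\max\{1,\ell/L\}\right\rceil.
\]

\begin{definition}[Random pattern]\label{def:pattern}
Lay out $R$ opening blocks, then $r$ \emph{segments}, then $R$ closing blocks. A segment consists of $L$ random blocks, one marked block and $L$ more random blocks. Random blocks are independent and uniform in $\cB$. The two marked blocks alternate, starting with the first. Then proceed as follows.
\begin{enumerate}
\item Join the exit of each block to the entry of the next. These edges and the tree edges form a spanning tree, the \emph{skeleton}. Count the very first entry as a write and the very last exit as a read.
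\item Go through the blocks in order. Join each read to a uniformly random member of the \emph{pool}, which is the set of unmatched writes of earlier blocks. These are the \emph{pool edges}.
\item Number the terminals $1,\dots,r$ in a uniformly random order.
\end{enumerate}
\end{definition}

The \emph{middle} blocks are the $N=r(2L+1)$ blocks in segments. At each of their reads, the pool size lies between $w-q\ge\ell-3q$ and $w\le\ell$. The closing blocks match the last $w$ writes by a uniform bijection. The pattern has $T=(N+2R)B$ nodes. We number them block by block, parents before children, by a fixed rule. The definitions give
\begin{equation}\label{eq:sizes}
\begin{gathered}
N\ge\Lambda\ell,\qquad \tfrac12\ln n\le T\le C(\ell+\ln\Delta),\\
2\Lambda\le r\le\min\{C\ell,\,T/12\},\qquad
\max\{T/\ell,\ T/r,\ \ell/r\}\le C\ln\Delta.
\end{gathered}
\end{equation}

\subsection{Statistical analysis}

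In the rest of this section we work in the Poisson model and assume
\begin{equation}\label{eq:lambda}
\lambda\le(1+\theta)^{-4}\gamma\,n^{k/2}\ell^{\,k/2-1}.
\end{equation}

Let $A=(a_1,\dots,a_r)\in[n]^r$. Draw a random pattern. Assign the variable $a_i$ to terminal $i$, and assign independent uniform variables to the edges. Each node then carries a $k$-tuple. If all assigned variables are distinct, these tuples form a set $H$ of size $T$. Indeed, two nodes with the same tuple would form a connected component.

Let $\mu_A(H)$ be the probability that the variables are distinct and yield $H$. For a set $K$ of tuples, put $\nu_A(K)=\sum_{H\supseteq K}\mu_A(H)$. Our statistic is
\[
F_A=(p\beta)^{-T}\sum_H\mu_A(H)\prod_{\alpha\in H}Y_\alpha.
\]
Every variable of $H$ outside $A$ appears twice, so
\[
f(A):=x_{a_1}\cdots x_{a_r}F_A=\sum_H\mu_A(H)\prod_{\alpha\in H}Z_\alpha.
\]
The function $f$ is symmetric, because the terminals are numbered at random. Let $b(K)$ be the number of variables outside $A$ that appear exactly once in $K$.

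\begin{lemma}[Spread]\label{lem:spread}
If $\Lambda$ and then $\Delta_0$ are large enough, then for all $A$ and all $K$,
\[
\lambda^{|K|}\,\nu_A(K)\le\Delta^{-b(K)/8}.
\]
\end{lemma}

We prove this in Appendix~\ref{app:spread}. We also require $\Lambda\ge1/\eta$.

\begin{lemma}\label{lem:moments}
For $\Delta_0$ large enough, the average of $\E f(A)$ over $A\in[n]^r$ is at least $e^{-\eta r}$. Moreover, for every $A$,
\[
\E f(A)^2\le e^{\eta r},\qquad \E f(A)^4\le3^{6T}.
\]
\end{lemma}

\begin{proof}
The average is the probability that at most $kT$ uniform variables are distinct. By \eqref{eq:sizes}, $T/n\le C(\ln\Delta)/\Delta$. So this probability is at least
\[
\exp\bigl(-(kT)^2/n\bigr)\ge\exp\bigl(-Cr(\ln\Delta)^2/\Delta\bigr)\ge e^{-\eta r}.
\]

By \eqref{eq:Z} and Lemma~\ref{lem:spread},
\[
\E f(A)^2=\sum_{H,H'}\mu_A(H)\mu_A(H')(1+\lambda)^{|H\cap H'|}
\le\sum_H\mu_A(H)\sum_{K\subseteq H}\Delta^{-b(K)/8}.
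\]
Fix a pattern that yields $H$. A subset $K$ is determined by whether it contains the first node and by the skeleton edges that it cuts. It cuts at most $b(K)$ of them. The inner sum is therefore at most
\[
2(1+\Delta^{-1/8})^T\le2\exp\bigl(Cr\Delta^{-1/8}\ln\Delta\bigr)\le e^{\eta r},
\]
where the last step uses $r\ge2/\eta$.

For the fourth moment, take $H_1,\dots,H_4$ and let $U_j=H_1\cup\dots\cup H_{j-1}$. By \eqref{eq:Z}, the expectation of the corresponding product is at most $\prod_{j=2}^4(1+2\lambda)^{|H_j\cap U_j|}$. For any set $U$ of tuples,
\[
\sum_H\mu_A(H)(1+2\lambda)^{|H\cap U|}=\sum_{K\subseteq U}(2\lambda)^{|K|}\nu_A(K)\le3^{|U|}.
\]
Summing over $H_4$, $H_3$ and $H_2$ in turn gives $3^{3T+2T+T}$.
\end{proof}

\subsection{Rounding}

For $i=2,\dots,r$, draw uniform variables $a_i^0,a_i^1\in[n]$ and a uniform sign $\sigma_i$, all independently. For $a\in[n]$, set
\begin{equation}\label{eq:V}
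V_a=2^{1-r}\sum_{\omega_2,\dots,\omega_r\in\{0,1\}}\ \Bigl(\prod_{i=2}^r\sigma_i^{\omega_i}\Bigr)F_{(a,a_2^{\omega_2},\dots,a_r^{\omega_r})}.
\end{equation}

\begin{lemma}\label{lem:round}
With probability at least $e^{-8T}$, there is a sign $\sigma$ such that $\sigma x_aV_a>e^{-T}$ for all but $320\eta n$ values of $a$.
\end{lemma}

\begin{proof}
Let $U(a)$ be the average of $f(a,a_2^{\omega_2},\dots,a_r^{\omega_r})$ over $\omega$. With probability $2^{1-r}$, independently of the data and the $a_i^\omega$, we have $\sigma_i=x_{a_i^0}x_{a_i^1}$ for every $i$. In that case $x_aV_a=U(a)\prod_{i\ge2}x_{a_i^0}$. It therefore suffices to study $U$. Write $\bar U$ and $\Var_aU$ for its mean and variance over uniform $a\in[n]$.

Take the Efron--Stein decomposition $f=\sum_{J\subseteq[r]}f_J$ under the uniform measure on $[n]^r$. Thus $f_J$ depends only on the coordinates in $J$ and has mean zero in each of them. Put
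\[
W_J=\E\|f_J\|_2^2,\qquad \Phi(u)=\sum_JW_Ju^{|J|}.
\]
Lemma~\ref{lem:moments} gives $\Phi(0)\ge e^{-2\eta r}$ and $\Phi(1)\le e^{\eta r}$.

Choose $J$ at random with probability $W_J2^{-|J|}/\Phi(1/2)$, and let $\pi=\Pr[1\in J]$. By symmetry, $\E|J|=\pi r$. Jensen's inequality gives
\[
2^{\pi r}\le\E2^{|J|}=\frac{\Phi(1)}{\Phi(1/2)}\le e^{3\eta r},
\]
so $\pi\le5\eta\le1/2$.

Averaging $f_J$ over two independent values of a coordinate in $J$ halves its second moment, and different components stay uncorrelated. Hence
\[
M:=\E\bar U^2=(1-\pi)\Phi(1/2),\qquad \E\,\Var_aU=2\pi\,\Phi(1/2)\le20\eta M.
\]
Also $M\ge W_\emptyset\ge e^{-2\eta r}$.

Let $\mathcal G$ be the event that $\Var_aU\le80\eta\bar U^2$ and $\bar U^2\ge M/4$. The failure of either condition contributes at most $M/4$ to $\E\bar U^2$, so $\E[\bar U^2\mathbf 1_{\mathcal G}]\ge M/2$. By convexity, $\E\bar U^4\le3^{6T}$. Cauchy--Schwarz now yields $\Pr[\mathcal G]\ge M^2/(4\cdot3^{6T})$.

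On $\mathcal G$, all but $320\eta n$ values of $a$ satisfy $|U(a)-\bar U|\le|\bar U|/2$. For these, $U(a)$ has the sign of $\bar U$, and $|U(a)|\ge e^{-\eta r}/4>e^{-T}$. Finally, $2^{1-r}\Pr[\mathcal G]\ge e^{-8T}$, since $2\le r\le T/12$.
\end{proof}

\section{Computing the Statistic}

In this section we assume in addition that
\begin{equation}\label{eq:p}
p\le C\delta^{-2}n^{-k/2}\ell^{\,1-k/2}.
\end{equation}
Fix $A$ with distinct entries, since otherwise $F_A=0$. A \emph{script} is a choice of all the random blocks. There are at most $C^T$ scripts.

For a given script, a \emph{walk of length $j$} assigns observed samples to the first $j$ nodes, subject to four rules. The two ends of a skeleton edge carry the same variable. Each read carries the variable of a write in the current pool, which is then removed. Each terminal carries an unused entry of $A$. Every other port carries a variable that is new and is not in $A$.

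A walk of length $T$ determines the pool edges and the numbering of the terminals. The pool sizes do not depend on the script, so all these outcomes have the same probability. Hence $F_A$ is a fixed positive multiple of
\begin{equation}\label{eq:walks}
\sum_{\text{scripts}}\ \sum_{\text{walks of length }T}\ \prod(\text{labels of the samples in the walk}).
\end{equation}
The multiple does not depend on $A$, and it does not affect the signs of the $V_a$.

\subsection{Backtracking}

\begin{lemma}\label{lem:dfs}
The signs of $V_1,\dots,V_n$ can be computed in space polynomial in $n$ and the number of samples, and in expected time $\Delta^{\ell/2}(2/\delta)^{CT}n^C$.
\end{lemma}

\begin{proof}
For each of the $n2^{r-1}$ tuples $A$ and each script, traverse the tree of walks depth first. To extend a walk, scan all samples. Only the current walk and a few counters are stored. It remains to bound the expected number of walks of each length $j\ge1$.

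Suppose the first $j$ nodes have $y_+$ writes, $y_-$ reads, $\rho$ terminals, and $g$ skeleton ports that lead to later nodes. They span $j-1$ skeleton edges, so
\[
kj=2(j-1)+g+y_++y_-+\rho.
\]
Moreover, $g\le kB$ and $y_+-y_-\le\ell+q$. The number of admissible sequences of tuples is at most $n^{j-1+g+y_+}\ell^{y_-}r^\rho$. Each sequence consists of distinct tuples, so it supports $p^j$ walks in expectation. Using \eqref{eq:p}, the bound $r\le C\ell$ and the identity above, the expected number of walks is at most
\[
(C/\delta^2)^j\,\ell\,\Delta^{(g+y_+-y_--\rho)/2}\le(C/\delta^2)^T\,\ell\,\Delta^{\ell/2+kB}.\qedhere
\]
\end{proof}

\subsection{Color coding}

For very small $\delta$ there are many walks, and it is faster to merge those that have the same continuations.

\begin{lemma}\label{lem:dp}
Up to a common positive factor, one can compute estimates $\widetilde V_a$ such that $\max_a|\widetilde V_a-V_a|\le e^{-T}$ with probability at least $1-e^{-10T}$. The time is $\Delta^{\ell}2^{CT}n^C$ times a polynomial in the number of samples.
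\end{lemma}

\begin{proof}
The pattern has $v=(kT-r)/2$ edges. Color $[n]\setminus A$ uniformly at random with $v$ colors. Let $F'_A$ be the part of $F_A$ in which the variables outside $A$ have distinct colors.

For a fixed script, the corresponding part of \eqref{eq:walks} is computed by dynamic programming over $j$. A state records the set of variables in the pool, the colors used, and the entries of $A$ used. It also records the at most $kB$ variables on pending skeleton ports and on writes of the current block. There are at most $(en/\ell)^\ell2^{v+r}n^{C}$ states.

Given the data, $F_A'$ has mean $\chi F_A$, where $\chi=v!/v^v\ge e^{-v}$. Every term in the expansion of $\E f(A)^2$ is nonnegative. So for each coloring, $\E(F'_A)^2\le\E F_A^2\le e^T$. Average $F'_A/\chi$ over $\lceil ne^{(13+k)T}\rceil$ independent colorings, and insert the results in \eqref{eq:V}. Each $\widetilde V_a$ has mean squared error at most $e^{-12T}/n$. Chebyshev's inequality and a union bound complete the proof.
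\end{proof}

\subsection{Putting it together}

Split off three disjoint lists of samples, of sizes
\[
m_1=\left\lceil(1+\theta)^5(1-\theta)^{-2}m_0\right\rceil,\qquad m_2=m_3=\lceil\theta m_0\rceil.
\]
For large $n$ this is possible by \eqref{eq:theta}. Put $m'=m_1/(1+\theta)$. The algorithm has three steps.

\begin{enumerate}
\item Run $\lceil e^{73T/\theta}\rceil$ independent \emph{trials}. A trial corrupts the first list and keeps an initial part of it whose length is Poisson with mean $m'$. It aborts if this length exceeds $m_1$. It then computes $u_a=\sgn V_a$ by Lemma~\ref{lem:dfs}, or $u_a=\sgn\widetilde V_a$ by Lemma~\ref{lem:dp}, breaking ties arbitrarily. In the first case, it aborts after $e^{10T}$ times the expected-time bound. It proposes both $u$ and $-u$.
\item Give each proposal the score $(\delta m_2)^{-1}\sum zu^\alpha$, summed over the second list. Keep only the best proposal $\hat x$ seen so far. Declare ``planted'' if the final best score is at least $1/4$.
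\item For exact recovery, output $\tilde x_i=\sgn\sum z\hat x^{\alpha\setminus\{i\}}$, summed over the samples of the third list that contain $i$.
\end{enumerate}

\begin{theorem}\label{thm:main}
For every $k\ge3$ and $\varepsilon\in(0,1/2]$ there are $c,C>0$ with the following property. Let $1\le\ell\le cn$, $\delta\in(0,1]$ and $m\ge(1+\varepsilon)m_0$. With probability $1-o(1)$, uniformly in $x$, $\ell$ and $\delta$:
\begin{itemize}
\item the test in Step 2 is correct, under $\PP_x$ and under $\QQ$;
\item under $\PP_x$, the vector $\hat x$ differs from $x$ in at most $\varepsilon n$ coordinates;
\item under $\PP_x$, if $\ell\le cn/(\log n)^{2/(k-2)}$, then $\tilde x=x$.
\end{itemize}
For even $k$, the last two statements hold up to a global sign. The algorithm can be run in time $(n/\ell)^{\ell/2}(2/\delta)^{C(\ell+\log n)}$ and space $(n/\delta)^C$. It can also be run in time $(n/\ell)^\ell2^{C\ell}(n/\delta)^C$.
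\end{theorem}

\begin{proof}
If $\ell<\ell_0$, use $\ell_0$ in its place. This lowers $m_0$ and costs a factor $n^{O(1)}$ in time. Take $c\le1/\Delta_0$. We use repeatedly that $m_0\delta^2=n\Delta^{k/2-1}/\gamma$.

\emph{Trials.} Over the randomness of the input, a corrupted list consists of independent samples of bias $\beta=(1-\theta)\delta$. Unless the Poisson length exceeds $m_1$, a trial therefore sees the Poisson model with $p=m'/(n)_k$. Conditions \eqref{eq:lambda} and \eqref{eq:p} hold by the choice of $m_1$.

The length exceeds $m_1$ with probability at most $e^{-\theta^2m'/3}$. This is at most $e^{-10T}$ for large $\Delta_0$, because $m'\ge n/\gamma$ and $T/n\le C(\ln\Delta)/\Delta$. A timeout, or a failure in Lemma~\ref{lem:dp}, also has probability at most $e^{-10T}$.

Call a trial successful if one of its proposals differs from $x$ in at most $320\eta n$ coordinates. By Lemma~\ref{lem:round}, this has probability at least $e^{-8T}-2e^{-10T}\ge e^{-9T}$. Apply Lemma~\ref{lem:amp} with $s=9T$, where $\psi$ is the success probability given the corrupted list. For all but an $e^{-9T}$ fraction of inputs, each trial succeeds with conditional probability at least $e^{-72T/\theta}$. Since $T\ge\frac12\ln n$, some trial succeeds with probability $1-o(1)$.

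\emph{Selection.} Let $\ov(u)=\langle u,x\rangle/n$. The expected score of $u$ is $\ov(u)^k+O(k^2/n)$ under $\PP_x$, and zero under $\QQ$. For large $\Delta_0$ we have $\delta^2m_2\ge4n/\eta^2$. By Hoeffding's inequality, all $2^n$ scores are then within $\eta$ of their means, except with probability $2^{n+1}e^{-2n}$.

Under $\QQ$, every score is thus below $1/4$. Under $\PP_x$, a successful trial supplies a proposal with $\ov(u)^k\ge1-640k\eta$. The best score therefore exceeds $1/4$, and
\[
\ov(\hat x)^k\ge1-640k\eta-3\eta\ge1-\varepsilon.
\]
After replacing $x$ by $-x$ if necessary when $k$ is even, $\ov(\hat x)\ge1-\varepsilon$. This proves the first two statements.

\emph{Clean-up.} Condition on $\hat x$. A sample of the third list contains $i$ with probability $k/n$. In that case, its vote has correlation $\delta(\ov(\hat x)^{k-1}+O(k^2/n))\ge\delta/3$ with $x_i$. The Chernoff bound gives
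\[
\Pr[\tilde x_i\ne x_i]\le\left(1-\frac kn+\frac kn\sqrt{1-\delta^2/9}\right)^{m_3}\le\exp\left(-\frac{k\delta^2m_3}{18n}\right).
\]
For small enough $c$, this is at most $n^{-2}$ in the stated range of $\ell$. A union bound gives $\tilde x=x$.

\emph{Resources.} There are $2^{O(T)}$ trials, and they reuse the same space. We have $T\le C(\ell+\log n)$ and $m_1\le Cn^{k/2}/\delta^2$. The two bounds follow from Lemmas~\ref{lem:dfs} and~\ref{lem:dp}.
\end{proof}

\section{A Matching Barrier for Kikuchi Trails}

Let $k=2h\ge4$. The level-$\ell$ Kikuchi graph has the $\ell$-subsets of $[n]$ as vertices. A sample with support $\alpha$ joins $S$ to $S\triangle\alpha$ whenever $|S\cap\alpha|=h$. Let $\mathcal T_t$ be the family of $t$-sets of sample indices that can be ordered into a trail, starting at any vertex.

\begin{theorem}\label{thm:barrier}
Fix an even $k\ge4$ and $\varepsilon\in(0,1)$, and suppose $m\le(1-\varepsilon)m_0$. Put $t_0=C\ell\log(en/\ell)$, with $C$ large enough. With probability $1-o(1)$ over the supports, every statistic
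\[
g=\sum_{t\ge t_0}\ \sum_{J\in\mathcal T_t}c_J\prod_{j\in J}z_j
\]
satisfies $|\E_{\PP_x}g|\le n^{-1}\sqrt{\Var_\QQ\,g}$ for every $x$. Here expectations are conditional on the supports, and the $c_J$ may depend on the supports arbitrarily.
\end{theorem}

\begin{proof}
Fix a trail of length $t$ from a vertex $S$. Put a token on each variable of $S$. Each step consumes $h$ tokens and creates $h$ new ones.

Replay the trail as follows. Keep a stack of unreleased tokens, initially those on $S$ in increasing order, and release them one at a time. When a release completes the set of inputs of a step, perform that step and push its outputs in increasing order. A token is an input of at most one step, so a release triggers at most one step. Every step is eventually performed, by induction along the trail. Exactly $\ell$ unconsumed tokens exist at all times.

Record which $t$ of the $\ell+ht$ releases trigger a step. For each step, record its other $h-1$ input tokens, its $h$ output variables, and its sample index. Together with $S$, this record determines the supports of $t$ distinct samples. They have these supports with probability $\binom nk^{-t}$. Therefore
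\[
\E|\mathcal T_t|\le\binom n\ell\binom{\ell+ht}{t}\left[m\binom{\ell}{h-1}\binom nh\Big/\binom nk\right]^t.
\]
The binomial theorem gives $\binom{\ell+ht}{t}\le h^t(h/(h-1))^{\ell+(h-1)t}$. The bracket is at most $(1+o(1))\,mk\binom{k-1}{h-1}\ell^{h-1}n^{-h}$. By \eqref{eq:gamma},
\[
\delta^{2t}\,\E|\mathcal T_t|\le(2en/\ell)^\ell\bigl((1+o(1))\,m/m_0\bigr)^t\le(2en/\ell)^\ell(1-\varepsilon/2)^t.
\]
Since $\ell\log(en/\ell)\ge\log n$, the sum over $t\ge t_0$ is at most $n^{-3}$ for large $C$. So $\sum_{t\ge t_0}\delta^{2t}|\mathcal T_t|\le n^{-2}$ with probability at least $1-1/n$. Finally, $\Var_\QQ\,g=\sum c_J^2$ and $|\E_{\PP_x}g|\le\sum|c_J|\delta^{|J|}$. Cauchy--Schwarz proves the claim.
\end{proof}

\section{Discussion and Open Questions}

Our patterns are built along a line. Building them along a binary tree would allow two large partial walks to be merged. Does this give a classical exponent below $\ell/2$ at the same number of samples, perhaps at the price of more space? We also do not know whether $\gamma_k$ is optimal among all families with $\ell$ open variables, particularly for odd $k$.

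The factor $(2/\delta)^{O(\ell+\log n)}$ removes the benefit of backtracking when the bias is polynomially small. It is open whether a square-root saving is possible there, or in the dense setting of tensor PCA.

\appendix
\section{Postponed Proof of Lemma~\ref{lem:spread}}\label{app:spread}

We may assume $K\ne\emptyset$ and $\nu_A(K)>0$. View the $t=|K|$ tuples as nodes. A variable that appears twice in $K$ is an \emph{inner edge}; let there be $y$ of these. Let $\rho$ be the number of entries of $A$ that appear in $K$. The remaining $b=b(K)$ ports are \emph{boundary ports}. Then
\begin{equation}\label{eq:ports}
kt=2y+b+\rho.
\end{equation}

A \emph{placement} is an injection $\phi$ from $K$ to the nodes of a pattern that, keeping port numbers, does three things. It sends inner edges to edges. It sends the port carrying $a_i$ to terminal $i$. It sends boundary ports to ports that are joined to nodes outside $\phi(K)$.

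If all variables are distinct and $K\subseteq H$, then some placement has the prescribed variables on its $y+b$ edges. Thus
\begin{equation}\label{eq:place}
\nu_A(K)\le n^{-y-b}\,\E[\text{number of placements}].
\end{equation}

\paragraph{Step 1: terminals.}
Since the pattern is connected and has terminals, $b+\rho\ge1$. We also have
\begin{equation}\label{eq:rho}
\rho\le b/2+t/L.
\end{equation}
To see this, take a terminal in the image of a placement. Two edge-disjoint skeleton paths lead from its node to the first and last blocks of its segment. Each has at least $L$ nodes. Either one of these paths lies in the image, or each of them contains a boundary port. Different terminals lie in different segments, so \eqref{eq:rho} follows.

\paragraph{Step 2: counting traces.}
The \emph{trace} of a placement consists of the map $\phi$, the set $I$ of positions of the blocks that meet its image, and the blocks at these positions. We consider only traces that can occur.

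A block in $I$ is \emph{special} if it is a fixed block, if it contains a boundary port, or if an inner edge joins one of its writes to a fixed block. Otherwise it is \emph{ordinary}. Let $n_s$ and $n_o$ count the special and ordinary blocks. Let $s$ count the opening and closing blocks in $I$.

A block in $I$ with no boundary port lies entirely in the image. In particular, a marked block in $I$ contains a boundary port or one of the $\rho$ terminals. Consequently,
\begin{equation}\label{eq:special}
n_s\le(kB+1)(s+b+\rho),\qquad t\le B(n_o+n_s).
\end{equation}

A tuple is a \emph{top} if it is sent to the first node of the pattern, or to a node whose parent is outside the image. Let $\tau$ be the number of tops. Then $t-\tau$ inner edges are skeleton edges, and the other $y-t+\tau$ are pool edges.

Encode a trace by listing its tops with their images in $[T]$, followed by one message for each block in $I$, in order. For a special block, the message is the word ``special'' and the block itself. For an ordinary block, it is the word ``ordinary'' and a number in $[kB]$ that locates the exit, as described below.

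We show that this encoding determines the trace. Suppose the blocks before position $i$ have been decoded, and let $S$ be the set of tuples placed in them. We have $i\in I$ exactly when block $i$ contains a top or the exit of block $i-1$ is an end of an inner edge. The decoder can check both conditions.

If the block is special, the message supplies it. Its tuples are then found by following inner edges down the tree, starting from the tops and the entry.

If the block is ordinary, it has no boundary port and no top. Its root tuple and entry are reached from the exit of block $i-1$. Explore the block from there. At a tuple whose parent port is known, another port is a read exactly when its inner edge leads into $S$. Now consider a port that is not a parent port, a read or the exit. Let $u$ be the tuple at its other end, and let $\deg_S(u)$ count the inner edges from $u$ to $S$. There are three cases.
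\begin{itemize}
\item If $u$ is a heavy child, then $\deg_S(u)=d$.
\item If $u$ is a light child, then $\deg_S(u)=d-1$.
\item If the port is a write, then $u$ lies in a later random block. Only its reads can lead into $S$. It has at most $d$ reads, and one of them leads to block $i$. So $\deg_S(u)\le d-1$.
\end{itemize}
The decoder can therefore recognize heavy children. It recovers each cluster by depth-first search, identifies the outlet, and continues to the next cluster if there is one. The exit is the only port that this test might misclassify. The message gives its position in the order in which the ports are examined. This recovers the block and its tuples.

Let $C_0=C_0(k,B)$ be the number of all possible blocks. Give each special message the weight $1/(2C_0)$, and each ordinary message the weight $1/(2kB)$. The weights of all messages sum to one. For a fixed list of tops, the decoder knows when to stop, so the message sequences are prefix-free. Their product weights thus sum to at most one.

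At most one top is sent to the first node, and there are at most $T$ choices for it. Every other top has a boundary port and has at most $T$ possible images. Hence
\begin{equation}\label{eq:kraft}
\sum_{\text{traces}}\ell^{-\tau}(2C_0)^{-n_s}(2kB)^{-n_o}\le(1+T/\ell)^{b+1}.
\end{equation}

\paragraph{Step 3: the probability of a trace.}
By \eqref{eq:B} and \eqref{eq:special}, the pattern has the prescribed blocks with probability at most
\[
|\cB|^{-n_o}\le(2kB)^{-n_o}\left(\frac{1+\theta}{\gamma}\right)^t\gamma^{Bn_s}.
\]
Independently, the terminals have the prescribed numbers with probability $1/(r)_\rho\le(3/r)^\rho$.

Condition on the whole script and expose the reads in order. A prescribed pool edge that is read in a middle block has conditional probability at most $1/(w-q)$. The $j\le kBs$ prescribed edges that are read in closing blocks have joint conditional probability at most $1/(w)_j\le(3/w)^j$. By \eqref{eq:B}, the product of these bounds is at most
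\[
3^{kBs}(1+\theta)^t\,\ell^{-(y-t+\tau)}.
\]

We must pay for the factors that are exponential in $s$. We do so using the reads that are not prescribed. Let $g_i$ be the number of inner pool edges written in block $i$, minus the number read there. For a block in $I$ without boundary ports, $g_i=0$ if it is random, $|g_i|=1$ if it is marked, $g_i\ge2$ if it is opening, and $g_i\le-2$ if it is closing. For the at most $b$ other blocks in $I$, we have $|g_i|\le kB$.

Take a middle block $j\notin I$. The number of inner pool edges written before it and read after it is
\[
\sum_{i<j}g_i=\frac12\Bigl(\sum_{i<j}g_i-\sum_{i>j}g_i\Bigr)\ge u,
\qquad\text{where } u:=\max\{0,\ s-kB(b+\rho)\}.
\]
The first read of block $j$ must avoid all these writes. This has conditional probability at most $1-u/w\le e^{-u/\ell}$. If $t\le N/2$, there are at least $N/2\ge\Lambda\ell/2$ such blocks, and we gain a factor $\Gamma=e^{-\Lambda u/2}$. If $t>N/2$, put $\Gamma=1$.

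Combining these estimates with \eqref{eq:special}, the probability of the trace is at most
\[
\Bigl[\ell^{-\tau}(2C_0)^{-n_s}(2kB)^{-n_o}\Bigr]\cdot
\gamma^{-t}(1+\theta)^{2t}\,\ell^{\,t-y}\,r^{-\rho}\,C_1^{\,s+b+\rho}\,\Gamma.
\]
Here $C_1>1$ depends only on $k$ and $B$, and in particular not on $\Lambda$. Choose
\[
\Lambda\ge\frac{2\ln C_1}{\ln(1+\theta)}.
\]
If $t\le N/2$, then $s\le u+kB(b+\rho)$, so $C_1^s\Gamma\le C_1^{kB(b+\rho)}$. If $t>N/2$, then $s\le\ell\le N/\Lambda<2t/\Lambda$, so $C_1^s\le(1+\theta)^t$. Summing over traces with \eqref{eq:kraft} gives
\[
\E[\text{number of placements}]\le C^{b+\rho}(1+T/\ell)^{b+1}\,\gamma^{-t}(1+\theta)^{3t}\,\ell^{\,t-y}\,r^{-\rho}.
\]

\paragraph{Step 4: conclusion.}
Insert this bound in \eqref{eq:place}, and use \eqref{eq:lambda} and \eqref{eq:ports}. We obtain
\[
\lambda^t\nu_A(K)\le(1+\theta)^{-t}\,\Delta^{(\rho-b)/2}\cdot(\ell/r)^\rho\,C^{b+\rho}(1+T/\ell)^{b+1}.
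\]
By \eqref{eq:sizes} and $b+\rho\ge1$, the last three factors together are at most $(C\ln\Delta)^{3(b+\rho)}$. For large $\Delta_0$, this is at most $\Delta^{(b+\rho)/12}$. Finally, \eqref{eq:rho} and $\Delta^{1/L}\le1+\theta$ yield
\[
\lambda^t\nu_A(K)\le(1+\theta)^{-t}\Delta^{(7\rho-5b)/12}\le(1+\theta)^{-t}\Delta^{t/L-b/8}\le\Delta^{-b/8}.
\]
This proves Lemma~\ref{lem:spread}. \qed

\end{document}
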